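\documentclass[letterpaper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\I{\mathbf 1}
\newcommand\eps{\epsilon}
\newcommand\cO{\mathcal O}
\newcommand\cQ{\mathcal Q}
\newcommand\tQ{\tilde{\mathcal Q}}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\cL{\mathcal L}
\newcommand\cW{\mathcal W}
\newcommand\cE{\mathcal E}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\algbox[2]{\par\medskip\noindent
\fbox{\parbox{.97\textwidth}{\textbf{Algorithm #1.} #2}}\par\medskip}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\huge Pin and Release}\\[.2cm]
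{\large Exact sampling of graphs with given degrees in linear time}\\[.5cm]
\parbox{.85\textwidth}{\small
\textit{Abstract.} A rejection sampler that meets a conflict discards an object that is still random almost everywhere. We keep the object, pin the few coordinates that have been exposed, and use a local Markov chain to release pins faster than it creates them. For labelled graphs with given degree sequence, with $m$ edges and maximum degree $\Delta$, this gives an exactly uniform sample in expected time $O(m)$ whenever $\Delta^2\le(2-\eps)m$. Linear time was previously known for $\Delta=O(m^{1/4})$, and the constant $2$ is where sequences stop being automatically graphical. The same algorithm covers regular graphs of every degree, power-law sequences with any exponent above $2$, and dense sequences that satisfy the Erd\H os--Gallai inequalities with room to spare.}
\end{center}

\section{Introduction}

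Many combinatorial families arise by imposing constraints on a family that is easy to sample. One can try to sample the constrained family by starting in the easy one and repairing each violation as it is found. The trouble is that every repair biases the sample a little.

The Expand and Contract algorithm of Zhao \cite{zhao} lets these biases accumulate and bounds their total. The exact algorithms descending from McKay and Wormald \cite{mw} cancel them by occasionally discarding the whole sample. In both cases the total bias must stay bounded. For graphs with $m$ edges and maximum degree $\Delta$, there are about $\Delta^2$ repairs, each with bias about $\Delta^2/m$, and so both approaches stop at $\Delta\approx m^{1/4}$.

We will instead convert the bias into a short list of coordinates whose values are known, conditional on which the sample is exactly uniform. If the list shrinks on average, then the number of repairs no longer matters. This idea is due to Fill and Huber \cite{fh}, who call it the randomness recycler. It is a form of strong stationary duality \cite{df}, and a related scheme for spin systems appears in \cite{fgy}. Our contribution is a way to make the list shrink for graphs with given degrees, even when the graphs are dense.

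\subsection{General results}

Let $\Omega\subseteq\{0,1\}^E$ be a nonempty finite family. A \textbf{pin} is a coordinate with a prescribed value. A \textbf{probe} is a randomised procedure that examines $X\in\Omega$ only through queries of two kinds. It may read a coordinate. It may also name a set of coordinates on which all members of $\Omega$ have the same positive number of ones, and receive one of these ones uniformly at random. Either query reveals one coordinate. The record $\tau$ of a run, consisting of its random choices and the answers it received, satisfies
\begin{equation}\label{eq:record}
\P(\tau\mid X)=c_\tau\,\I\{X\text{ agrees with }\tau\},
\end{equation}
where $c_\tau$ does not depend on $X$.

A probe \textbf{for} a function $f$ has output of mean $f(X)$ for every $X\in\Omega$. It has \textbf{amplitude} $a$ if the output lies in $[-a,a]$, and \textbf{cost} $b$ if it makes at most $b$ queries in expectation for every $X$. We require of every probe that each moment of its number of steps be bounded, independently of $X$ and of the size of the problem.

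\algbox{A}{Release: attempting to remove one pin.\\[4pt]
Inputs:
\begin{enumerate}\itemsep0pt
\item A uniformly random member $X$ of $\Omega_\xi=\{X\in\Omega:X_e=\xi\}$.
\item A symmetric Markov chain on $\Omega$ which, from $X$, changes coordinate $e$ with probability $t(X)=\theta\alpha(X)(1+f(X))$. Here $\alpha(X)=|X_e-p|$, and $0<p<1$ and $0<\theta\le\frac14$ are known.
\item A probe for $f$ of amplitude $a>0$ and cost $b$, with $a(1+b)\le\frac1{20}$.
\end{enumerate}
Put $q=p$ if $\xi=1$ and $q=1-p$ if $\xi=0$, and put $s=1-\theta(1-q)(1+a)-\theta q(1-a)$.\\[4pt]
Algorithm:
\begin{enumerate}\itemsep0pt
\item[(1)] Move $X$ by one step of the chain.
\item[(2)] Choose \emph{drop}, \emph{keep} or \emph{probe}, with probabilities proportional to $\theta q(1-a)$, $s\I\{X_e=\xi\}$ and $2\theta a\alpha(X)$ respectively.
\item[(3)] On \emph{drop}, return no pins. On \emph{keep}, return the pin $X_e=\xi$.
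\item[(4)] On \emph{probe}, run the probe, with output $Z$. Toss a coin of bias $(a-Z)/2a$ if $X_e=\xi$, and $(a+Z)/2a$ otherwise. On heads, return $e$ and the coordinates revealed by this run, pinned at their current values. On tails, forget the run and go to (2).
\end{enumerate}}

\begin{proposition}\label{prop:release}
Conditional on the final option and its record, $X$ is uniform on the members of $\Omega$ that agree with the returned pins. The change in the number of pins has mean at most $-\theta/2$ and bounded moments. Moreover, inputs 2 and 3 alone imply $|\Omega_\xi|\ge0.9\,q|\Omega|$.
\end{proposition}

\begin{proof}
By symmetry of the chain, the law of $X$ after step (1) is $F(X)/|\Omega_\xi|$, where $F=1-t$ on $\Omega_\xi$ and $F=t$ elsewhere. Let $\psi(X)$ be the probability of heads in step (4). Since $\alpha=1-q$ on $\Omega_\xi$ and $\alpha=q$ elsewhere, substitution gives
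\[F(X)=\theta q(1-a)+s\I\{X_e=\xi\}+2\theta a\alpha(X)\psi(X).\]
Given $X$, each option is final with probability equal to its term divided by $F(X)$. The joint probability of $X$ and that option is therefore the term divided by $|\Omega_\xi|$. The first two terms are constant on $\Omega$ and $\Omega_\xi$ respectively. By (\ref{eq:record}), the third splits, according to $X_e$ and the record, into constant multiples of indicators of the returned pins. This proves uniformity.

Let $\mu=|\Omega_\xi|/|\Omega|$. Symmetry also shows that $t$ has the same sum over $\Omega_\xi$ as over its complement. As $|f|\le a$, we get $\mu(1-q)=\gamma(1-\mu)q$ for some $\gamma\in[\frac{1-a}{1+a},\frac{1+a}{1-a}]$. Thus $\mu/q$ lies between $1$ and $\gamma$, which gives the last claim. The pin is dropped with probability $\theta q(1-a)/\mu\ge0.85\,\theta$. The expected number of additional pins is at most
\[2\theta ab\sum_X\frac{\alpha(X)}{|\Omega_\xi|}=2\theta ab(1-q)(1+\gamma^{-1})\le0.22\,\theta.\]
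Finally, $s\ge\frac12$, so each visit to step (2) chooses \emph{probe} with probability at most $\frac1{10}$. The moment bounds follow from those of the probe.
\end{proof}

Probes can be combined. For a product, we run them independently, so amplitudes multiply and costs add. For a sum, we run one of them, chosen with probability proportional to its amplitude, and rescale; then both $a$ and $ab$ add. We also need two operations supplied by Bernoulli factories \cite{ko,np}. The factory below follows Huber \cite{huber1,huber2}, and we include a proof because we need all moments.

\begin{lemma}\label{lem:factory}
Suppose $f$ has a probe of amplitude $a$ and cost $b$.
\begin{enumerate}\itemsep0pt
\item[(i)] If $|f|\le\delta$ on $\Omega$, then $f$ has a probe of amplitude $2\delta$ and cost $O_{a/\delta}(b)$.
\item[(ii)] If the output lies in $[0,1]$ and $f\ge c>0$ on $\Omega$, then $1/f$ has a probe with output in $[0,2/c]$ and cost $O_c(b)$.
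\end{enumerate}
\end{lemma}

\begin{proof}
We first turn a coin of unknown bias $q$ into one of bias $Aq$, given that $Aq\le1-\beta$. Consider repeating the following until it returns: with probability $1/(1+A)$ return tails, and otherwise toss the $q$-coin and return heads if it shows heads. This gives a coin of bias $Aq/(1+Aq)$.

Start a counter at $i=1$. In stage $l=1,2,\ldots$, toss this new coin repeatedly, lowering $i$ by one on heads and raising it by one on tails, until $i\in\{0,4^l\}$. If $i=0$, output heads. Otherwise let $\gamma_l=1+\beta2^{-l-1}$. With probability $1-\gamma_l^{-i}$ output tails; failing that, replace $A$ by $\gamma_lA$ and begin the next stage.

Throughout, $Aq\le e^{-\beta/2}$, so the counter has upward drift bounded away from zero. The length of stage $l$ therefore has $k$th moment $O_k(4^{lk})$, while stage $l+1$ is reached with probability at most $\exp(-\beta2^{l-2})$. Hence the running time has bounded moments. The quantity $(Aq)^i$, replaced by $1$ or $0$ on output, is a bounded martingale, so the output has the required bias.

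For (i), we may assume $2\delta<a$. The probe gives a coin of bias $(a+f)/2a$, which we scale to $(a+f)/(a+2\delta)$. Its complement has bias $(2\delta-f)/(a+2\delta)$, which we scale to $(2\delta-f)/4\delta\le\frac34$. Output $-2\delta$ on heads and $2\delta$ on tails.

For (ii), put $\omega=1-c/2$ and build a coin of bias $(1-f)/\omega$. Choose $i\ge0$ with probability $(1-\omega)\omega^i$. Output $2/c$ if $i$ tosses all show heads, and $0$ otherwise. The mean is $\sum_i(1-f)^i=1/f$.

In these compositions, the work done by a subroutine call is independent of the event that the call is made. Wald's identity then bounds the cost, and Minkowski's inequality bounds the moments.
\end{proof}

\subsection{Graphs with given degrees}

Let $d_1\ge\cdots\ge d_n\ge1$ be a graphical sequence, with $\Delta=d_1$ and $M=2m=\sum_id_i$. For $0<\eps\le\frac12$, call it \textbf{$\eps$-flexible} if
\begin{align}
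(1+\eps)\sum_{i\le k}d_i&\le k^2+\sum_{i>k}\min(d_i,k)\qquad(1\le k\le n),\tag{F1}\\
\sum_{i\le\Delta}d_i&\le(1-\eps)M,\tag{F2}\\
\Delta&\le M^{1-\eps}.\tag{F3}
\end{align}
By the Erd\H os--Gallai theorem, every graphical sequence satisfies all three with $\eps=0$.

Our main result, Theorem \ref{thm:main}, is that \emph{for every $\eps$-flexible sequence, an exactly uniform simple graph can be sampled in expected time $O_\eps(m)$}. In Section \ref{sec:families} we deduce this for all sequences with $\Delta^2\le(1-\eps)M$, for regular graphs of every degree, and for power laws with exponent above $2$. Zhao \cite{zhao} asked whether linear time is possible for every degree sequence. We do not settle that question, but Remark \ref{rem:sharp} shows that extending our range to $\Delta^2\le(1+\eps)M$ would already settle it for all sequences with $m=\Theta(n^2)$.

We count arithmetic on $O(\log m)$-bit integers, and the drawing of such an integer at random, as one step. We use a hash table with constant expected time per operation.

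\section{Motivating examples}

The two examples here explain the construction in Section \ref{sec:graph}; the proofs do not depend on them.

\subsection{Subsets of a given size}

Let $\Omega$ consist of the $k$-subsets of $\{1,\ldots,n\}$. With probability $\theta$, exchange coordinate $e$ with a uniformly random coordinate. This changes $X_e$ with probability exactly $\theta|X_e-k/n|$, so Algorithm A applies with $f=0$ and never pins a new coordinate. It works because the constraint itself determines the number of available moves.

\subsection{Regular graphs}

To insert an edge $uv$ by a 2-swap, we need a neighbour of $u$ and a neighbour of $v$ that are not adjacent. In a regular graph of degree about $n/2$, the proportion of such pairs can be close to $0$ or close to $1$, so $f$ is far from small.

Longer alternating cycles do better. The adjacency matrix $A$ and its complement are both multiples of doubly stochastic matrices. So if the walk that alternates between edges and non-edges mixes, the number of long alternating walks from $u$ to $v$ is almost independent of the graph.

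For irregular graphs, the same balance can be restored by weights. If $(p_{xy})$ is any matrix with row sums $d_x$, then \emph{every} graph with these degrees satisfies
\[\sum_yA_{xy}(1-p_{xy})=\sum_y(1-A_{xy})p_{xy}.\]
Thus the weights $|A_{xy}-p_{xy}|$ balance edges against non-edges at each vertex. They are also at least $\min(p_{xy},1-p_{xy})$, which will make the walk mix whatever the graph is.

\section{Graphs with given degree sequence}\label{sec:graph}

\subsection{Introduction}

The classical sampler matches half-edges at random and waits for a simple graph, which is efficient for bounded degrees. McKay and Wormald \cite{mw} removed loops and double edges by switchings, and obtained an exact sampler for $\Delta=O(m^{1/4})$. Gao and Wormald extended this to $d$-regular graphs with $d=o(\sqrt n)$ \cite{gw1} and to power laws with exponent at least $2.8811$ \cite{gw2}. Arman, Gao and Wormald \cite{agw} made all three algorithms much faster, and theirs is the closest result to ours.

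Asymptotically uniform samplers have a similar range. Zhao \cite{zhao} obtained time $O(m)$ for $\Delta=o(m^{1/4})$, and Janson \cite{janson} analysed repair by switchings when the degrees have bounded second moment. The sequential algorithm of Bayati, Kim and Saberi \cite{bks} has recently been shown to work for $\Delta=O(m^{1/4}/\log m)$ \cite{kvv}.

The switch chain \cite{ktv} reaches further, at a higher price. It mixes in polynomial time for regular sequences \cite{cdg}, under stability conditions \cite{gg}, and for all bipartite sequences \cite{fqw}. A recent preprint \cite{openai} announces polynomial mixing, and a polynomial-time exact sampler, for all graphical sequences. Robertson \cite{robertson} proved a much smaller mixing bound when $m\ge C\Delta^8$. Table \ref{tab} compares these results; we use none of them in our proofs.

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|l|l|l|}
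\hline
Algorithm&Runtime&Range&Output\\
\hline
McKay--Wormald&$O(m^2\Delta^2)$&$\Delta=O(m^{1/4})$&exact\\
Expand and Contract&$O(m)$&$\Delta=o(m^{1/4})$&asymptotic\\
Arman--Gao--Wormald&$O(m)$&$\Delta=O(m^{1/4})$&exact\\
&$O(nd+d^4)$&regular, $d=o(\sqrt n)$&exact\\
&$O(m)$&power law, $\gamma\ge2.8811$&exact\\
Switch chain \cite{robertson}&$O(\Delta^2m\log m)$&$m\ge C\Delta^8$&approximate\\
Switch chain \cite{openai}&$O(n^8)$&all&approximate\\
\hline
Pin and Release&$O(m)$&$\Delta^2\le(2-\eps)m$&exact\\
&$O(nd)$&regular, all $d$&exact\\
&$O(m)$&power law, $\gamma>2$&exact\\
\hline
\end{tabular}
\caption{Samplers for graphs with given degrees. For the switch chain, the runtime shown is the mixing time.}\label{tab}
\end{table}

From now on, $d$ is $\eps$-flexible and $M$ is large in terms of $\eps$. The letters $c$ and $C$ denote positive constants that depend only on $\eps$ and may change from line to line.

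\subsection{Edge weights}

A \textbf{refinement} of $d$ replaces each vertex $i$ by a vertex of degree $h_i\in[1,d_i]$ together with $d_i-h_i$ auxiliary leaves. Write $h(S)$ for the total degree, or \textbf{volume}, of a vertex set $S$. The letter $\Delta$ always refers to $d$ itself. Every refinement satisfies
\begin{equation}\label{eq:cuts}
(1+\eps)h(S)\le|S||T|+h(T^c)\ \text{ if }S\subseteq T,\qquad
h(S)\le(1-\eps)M\ \text{ if }|S|\le\Delta.
\end{equation}
For $d$ itself, the second inequality is (F2). The first follows from (F1), because with $k=|S|$ its right side is at least $k^2+\sum_{y\notin S}\min(d_y,k)$. For a refinement, apply the inequalities for $d$ to the sets of original vertices from which $S$ and $T$ come.

Our weights approximate the maximum entropy edge probabilities of \cite{bh,cds}. Given a positive function $g$, put
\[\lambda(t)=\frac{t\,g(t)}{\sqrt M},\qquad p(s,t)=\frac{\lambda(s)\lambda(t)}{1+\lambda(s)\lambda(t)}.\]

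\begin{lemma}\label{lem:weights}
For any $\eta>0$ and any refinement $h$, we can compute in time $O_{\eps,\eta}(M)$ a function $g:\{1,\ldots,\Delta\}\to[1/C,C]$, with values in a fixed finite set of rationals, such that $|\sum_yp(t,h_y)-t|\le\eta t/2$ for all $t$. The constant $C$ does not depend on $\eta$.
\end{lemma}

\begin{proof}
We find an exact solution, bound it, and then approximate it.

\emph{Existence.} Let $\Psi(\beta)=\sum_{x,y}\log(1+e^{\beta_x+\beta_y})-2\sum_xh_x\beta_x$, where the first sum is over all ordered pairs, including $x=y$. With $S_t=\{\beta>t\}$ and $T_t=\{\beta>-t\}$,
\[\Psi(\beta)\ge\sum_{x,y}(\beta_x+\beta_y)_+-2\sum_xh_x\beta_x
=2\int_0^\infty\big(|S_t||T_t|+h(T_t^c)-h(S_t)\big)\,dt.\]
By (\ref{eq:cuts}), the integrand is nonnegative, and it is at least $\eps$ for $t<\|\beta\|_\infty$. So $\Psi$ attains its minimum. At a minimiser, put $\lambda_x=e^{\beta_x}$ and
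\[D(\lambda)=\sum_y\frac{\lambda\lambda_y}{1+\lambda\lambda_y}.\]
Then $D(\lambda_x)=h_x$. The function $D$ increases to the number of vertices, which exceeds $\Delta$, and $D(\lambda)/\lambda$ decreases. Hence $\lambda(t)=D^{-1}(t)$ defines a nondecreasing function $g$ on $(0,\Delta]$ that solves the equations exactly. Write $g_x=g(h_x)$ and $p(S,T)=\sum_{x\in S,y\in T}p(h_x,h_y)$.

\emph{Bounds.} Order the vertices by decreasing degree, and let $W$ consist of all but the first $\lfloor(1+\eps/2)\Delta\rfloor$. By (\ref{eq:cuts}), $h(W)\ge\eps M/2$. If $y\in W$, then more than $(1+\eps/2)\Delta$ vertices $x$ have $\lambda_x\ge\lambda_y$, so $D(\lambda(\Delta))=\Delta$ forces $\lambda(\Delta)\lambda_y\le2/\eps$. With $\tau=\sum_yh_yg_y/M$, it follows that for all $t\le\Delta$,
\[\frac\eps3\lambda(t)\sum_{y\in W}\lambda_y\le t\le\lambda(t)\tau\sqrt M.\]
The right inequality gives $g\ge1/\tau$, and the left then gives $g\le6\tau/\eps^2$. It remains to bound $\tau$ from above.

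Put $\delta=\eps^3/100$ and $L=\delta^{-2}$, and suppose $\tau>2L^{3\lceil1/\delta\rceil+1}$. For some $s=L^{3i}$ with $1\le i\le\lceil1/\delta\rceil$, the set $Y$ of vertices with $\max(g_x,1/g_x)\in[s/L,sL]$ has volume at most $\delta M$. Let $S=\{g>sL\}$ and $T=\{g>L/s\}$; these are initial segments with $S\subseteq T$. The set $S$ contains $\{g\ge\tau/2\}$. Since $g$ has weighted mean $\tau$ and is at most $6\tau/\eps^2$, we get $h(S)\ge\eps^2M/12$. If $x\notin S\cup Y$ and $y\notin T\cup Y$, then $g_xg_y\le L^{-2}$. Hence $p(S^c,T^c)\le3\delta M$, and
\[p(S,T)=h(S)-h(T^c)+p(S^c,T^c)\le h(S)-h(T^c)+3\delta M.\]

Let $S'$ and $T'$ be the shortest initial segments with $h(S\setminus S')<\delta M$ and $h(T\setminus T')<\delta M$. Then $S'\subseteq T'$. Call their last vertices $x_0$ and $y_0$. The sets $(S\setminus S')\cup\{x_0\}$ and $(T\setminus T')\cup\{y_0\}$ each have volume at least $\delta M$, and between them $g_xg_y\ge L^2$ and $\lambda_x\lambda_y\le\lambda_{x_0}\lambda_{y_0}$. Therefore
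\[M\ge p(S,T)\ge\frac{L^2\delta^2M}{1+\lambda_{x_0}\lambda_{y_0}},\]
which shows that $p(h_x,h_y)\ge1-\delta$ on $S'\times T'$. Consequently,
\[|S'||T'|\le p(S,T)+2\delta M\le h(S')-h(T'^c)+7\delta M.\]
Now (\ref{eq:cuts}) gives $\eps(\eps^2/12-\delta)\le7\delta$, which is false. So $\tau\le C$, and $1/C\le g\le C$.

\emph{Computation.} At $\lambda=\lambda(t)$ we have $\lambda D'(\lambda)\ge(\eps/3)^2\lambda\sum_{y\in W}\lambda_y\ge ct$, so $\log g$ is $C$-Lipschitz in $\log t$. Fix a small $\eta'$, and divide $\{1,\ldots,\Delta\}$ into $O(\log M)$ intervals within which ratios are at most $1+\eta'$. As candidates, take the nondecreasing functions that are constant on each interval, with values in a fixed finite set of rationals approximating $[1/C,C]$ to within a factor $1+\eta'$. There are $(\log M)^{O_{\eps,\eta'}(1)}$ candidates.

Multiplying $\lambda(s)\lambda(t)$ by a factor changes $p(s,t)$ by at most that factor, so some candidate solves the equations with relative error $O_\eps(\eta')$. The error of any candidate can be determined to within $O_\eps(\eta')$ by rounding $t$ and each $h_y$ down within its interval. Once the vertices in each interval have been counted, this takes polylogarithmic time. We take the best candidate.
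\end{proof}

Our algorithm will pass through refinements by merging leaves into their vertices, finishing one vertex before starting the next. It will hold at most $K=M^{\eps/2}$ pins, each declaring a vertex pair to be an edge or a non-edge. Note that $K\Delta/M\le M^{-\eps/2}$ by (F3).

Given the current graph and a set $P$ of pins, delete the pinned edges and any resulting isolated vertices, and call the result $H$. From now on, $h_x$ denotes the degree in $H$, which depends only on the refinement and on $P$. Put
\[N=\sum_xh_x,\qquad\lambda_x=\lambda(h_x),\qquad p_{xy}=p(h_x,h_y),\qquad U=\{y:h_y\le M/\Delta\},\]
allowing $x=y$. If $g$ is recomputed $O_{\eps,\eta}(1)$ times at equal intervals, then at all times:
\begin{enumerate}\itemsep0pt
\item[(W1)] $p_{xy}\le Ch_xh_y/M$, and $M/2\le N\le M$.
\item[(W2)] $h(U)\ge cM$, and for $y\in U$ we have $p_{xy}\ge ch_xh_y/M$ and $1-p_{xy}\ge c$.
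\item[(W3)] $\rho_x=\sum_yp_{xy}-h_x$ satisfies $|\rho_x|\le\eta h_x$.
\end{enumerate}
Indeed, fewer than $\Delta$ vertices have degree above $M/\Delta$, so (\ref{eq:cuts}) gives $h(U)\ge\eps M-2K$. The other claims in (W1) and (W2) follow from the bounds on $g$. For (W3), merging $\eta'M$ leaves and deleting the pinned edges alters only vertices of total volume $O(\eta'M+K\Delta)$. This changes $\sum_yp(t,h_y)$ by at most $Ct(\eta'+K\Delta/M)$, which is below $\eta t/2$ for small $\eta'$.

\subsection{Long switchings}

Fix a refinement and a set $P$ of at most $K$ pins. Let $\Omega$ be the set of possible graphs $H$, assumed nonempty, and let $uv$ be an unpinned pair of distinct vertices of $H$. A probe may test a pair or ask for a random neighbour of a vertex. It can also choose a vertex $x$ with probability $h_x/N$ without any query.

We write $f=\cO(s)$ if $f$ has a probe of amplitude $O(s)$ and cost $O(1)$, uniformly in any vertices on which $f$ depends. The implied constants depend only on $\eps$, and on a parameter $j$ when it appears as a subscript. They do \emph{not} depend on $\eta$, which we assume small, although the number of steps of the probe may.

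Let $A$ be the adjacency matrix of $H$, and put
\[R_{xy}=A_{xy}(1-p_{xy}),\quad Q_{xy}=(1-A_{xy})p_{xy},\quad\kappa_x=\sum_yR_{xy},\quad\kappa=\sum_x\kappa_x,\quad\nu_x=\frac{\kappa_x}\kappa.\]
Then $\sum_yQ_{xy}=\kappa_x+\rho_x$. By (W2),
\begin{equation}\label{eq:lower}
R_{xy}+Q_{xy}=|A_{xy}-p_{xy}|\ge ch_xh_y/M\qquad(y\in U).
\end{equation}
Summing over $y$ shows that $ch_x\le\kappa_x\le h_x$ for every $H\in\Omega$.

The ratio $\kappa_x/h_x$ is the mean of $1-p_{xy}$ over a random neighbour $y$ of $x$, and $\kappa/N$ is its mean over a random $x$. By Lemma \ref{lem:factory}(ii), these ratios and their reciprocals are $\cO(1)$, with nonnegative probes. Also, $\rho_x/h_x$ is the mean of the bounded quantity $Np_{xy}/h_xh_y-1$ over a random vertex $y$. This needs no queries, so (W3) and Lemma \ref{lem:factory}(i) give $\rho_x/h_x=\cO(\eta)$ with cost zero.

Define matrices $\cR_{xy}=R_{xy}/\kappa_x$ and $\cQ_{xy}=Q_{xy}/\kappa_x$. For any matrix $\cS$, call $\cS[x,y]=\cS_{xy}/\nu_y$ its \textbf{density}. By (W1), $\cQ[x,y]=\kappa Q_{xy}/\kappa_x\kappa_y=\cO(1)$. Densities compose according to
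\begin{gather*}
(\cS\cS')[x,y]=\sum_z\nu_z\cS[x,z]\cS'[z,y],\\
(\cR\cS)[x,y]=\sum_z\frac{R_{xz}}{\kappa_x}\cS[z,y],\qquad
(\cS\cR)[x,y]=\sum_z\frac{R_{yz}}{\kappa_y}\cS[x,z].
\end{gather*}
Each sum is an average over a random vertex or a random neighbour, with a weight that is $\cO(1)$. So each composition multiplies the product of the amplitudes by at most $C$, and adds at most $C$ to the sum of the costs.

\begin{lemma}\label{lem:mix}
There is an integer $r=r(\eps)\ge2$ with the following property. Let $j\ge1$, and let $k$ be distributed as $rj+\mathrm{Bin}(rj,\frac12)$. Then each of
\[\E_k\big((\cQ\cR)^k\cQ\big)[u,v]\qquad\text{and}\qquad\E_k\big(\cR(\cQ\cR)^k\big)[u,v]\]
equals $1+f_1+\cO_j(\eta)$, where $f_1$ has a probe of amplitude $O(2^{-j})$ and cost $O(j)$.
\end{lemma}

\begin{proof}
The row sums of $\cQ$ are $1+\sigma_x$, where $\sigma_x=\rho_x/\kappa_x=\cO(\eta)$. We first correct them. Let $\bar\sigma=\sum_x\nu_x\sigma_x$, take $\zeta=C\eta$ large enough that $3|\sigma_x|\le\zeta$ always holds, and define
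\[\tQ[x,y]=(1-\zeta)\big(\cQ[x,y]-\sigma_x-\sigma_y+\bar\sigma\big)+\zeta.\]
This density is symmetric and at least $(1-\zeta)\cQ[x,y]$, and $\tQ$ has row sums $1$. Thus $\tQ$ and $\cR$ are both Markov matrices, reversible with respect to $\nu$. The density of $\tQ-\cQ$ is $\cO(\eta)$, so by telescoping, replacing $\cQ$ by $\tQ$ changes the two expressions in the lemma by $\cO_j(\eta)$.

Let $\cW=\tQ\cR$ and $\cL=\frac12(\cW+\cW^2)$, so that $\E_k\cW^k=\cL^{rj}$. Let $\varphi$ have mean $0$ and norm $1$ in $L^2(\nu)$, and put $\chi=\cR\varphi$. Expanding the square and using $\langle\varphi,\cR\chi\rangle=\|\chi\|^2$ gives
\[2-2\langle\varphi,\cW\varphi\rangle=\sum_{x,y}\nu_x\nu_y\big(\cR[x,y]+\tQ[x,y]\big)(\varphi_x-\chi_y)^2.\]
By (\ref{eq:lower}), $\cR[x,y]+\tQ[x,y]\ge c$ when $y\in U$. Also $\sum_x\nu_x(\varphi_x-\chi_y)^2\ge1$ for every $y$. The right side is therefore at least $c\,\nu(U)$, and so
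\[\|\cL\varphi\|^2\le\big\|\tfrac12(\varphi+\cW\varphi)\big\|^2\le\tfrac12\big(1+\langle\varphi,\cW\varphi\rangle\big)\le1-c.\]

Let $\Pi$ be the matrix of density $1$, and put $\cE=\cL^r-\Pi$. Since $\cL$ has density at most $C$,
\[|\cE[x,y]|=\big|\big\langle\cL[x,\cdot]-1,\ \cL^{r-2}(\cL[\cdot,y]-1)\big\rangle\big|\le C^2(1-c)^{(r-2)/2}\]
for every $H\in\Omega$. Let $C_0\ge1$ be the factor lost in amplitude by one composition, and fix $r$ so that this bound is at most $1/4C_0$. The density of $\cE$ is $\cO(1)$, so Lemma \ref{lem:factory}(i) gives it a probe of amplitude $1/2C_0$ and cost $O(1)$. The density of $\cL^{rj}-\Pi=\cE^j$ then has a probe of amplitude $2^{-j}$ and cost $O(j)$. As $\Pi\tQ=\cR\Pi=\Pi$, we may take $f_1=(\cE^j\tQ)[u,v]$ in the first case and $f_1=(\cR\cE^j)[u,v]$ in the second.
\end{proof}

A \textbf{$k$-tour} of $H$ is a sequence $z=(z_0,\ldots,z_{2k+1})$, with $z_0=u$ and $z_{2k+1}=v$, whose $2k+2$ cyclically consecutive pairs are alternately edges and non-edges. A loop $xx$ counts as a non-edge. With indices taken cyclically, give it the weight
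\[w(z)=\kappa\prod_{i=0}^{2k+1}\frac{|A_{z_iz_{i+1}}-p_{z_iz_{i+1}}|}{\kappa_{z_i}}.\]
Put $\alpha=|A_{uv}-p_{uv}|$. The total weight of the $k$-tours is
\begin{equation}\label{eq:total}
\sum_zw(z)=\begin{cases}\alpha\,\big((\cQ\cR)^k\cQ\big)[u,v]&\text{if }uv\in H,\\[2pt]
\alpha\,\big(\cR(\cQ\cR)^k\big)[u,v]&\text{if }uv\notin H.\end{cases}
\end{equation}

A tour is \textbf{proper} if its pairs are distinct and unpinned, and none is a loop. Exchanging the edges and non-edges of a proper tour gives a graph $H^z\in\Omega$, of which $z$ is again a proper tour. For proper $z$, define $\bar w(z)$ in the same way as $w(z)$, but using
\[\bar\kappa_x=h_x-\sum_{y:\,xy\in H\cap H^z}p_{xy}\qquad\text{and}\qquad\bar\kappa=\sum_x\bar\kappa_x.\]

\algbox{B}{One long switching through $uv$.
\begin{enumerate}\itemsep0pt
\item[(1)] Choose $k$ as in Lemma \ref{lem:mix}.
\item[(2)] If $uv\in H$, let $z_1z_2,\ldots,z_{2k-1}z_{2k}$ be independent uniform oriented edges. Otherwise, let $z_1$ and $z_{2k}$ be random neighbours of $u$ and $v$, and let $z_2z_3,\ldots,z_{2k-2}z_{2k-1}$ be independent uniform oriented edges. Write $\pi(z)$ for the probability of this proposal given $k$, namely $N^{-k}$ or $N^{1-k}/h_uh_v$.
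\item[(3)] If $z$ is a proper tour, replace $H$ by $H^z$ with probability $\theta\bar w(z)/\pi(z)$.
\end{enumerate}}

\begin{proposition}\label{prop:switch}
The constants $j$, $\eta$ and $\theta$ can be chosen, depending only on $\eps$, so that Algorithm B runs in constant expected time and supplies inputs 2 and 3 of Algorithm A, with $e=uv$ and $p=p_{uv}$.
\end{proposition}

\begin{proof}
\emph{Implementation.} By (W1), in both cases of step (2),
\begin{equation}\label{eq:ratio}
\frac{w(z)}{\alpha\,\pi(z)}=\beta(z)\,\frac\kappa N\prod_{i=0}^{2k+1}\frac{h_{z_i}}{\kappa_{z_i}},
\end{equation}
where $0\le\beta(z)\le C^{k+1}$ is an explicit function of the degrees along $z$. The same formula holds with bars. We have $\kappa_x\le\bar\kappa_x\le h_x$, and $\bar\kappa_x/h_x$ is the mean of $1-p_{xy}\I\{xy\text{ is not on }z\}$ over a random neighbour $y$. So both versions of (\ref{eq:ratio}) have nonnegative probes of amplitude and cost $O_j(1)$. For a small enough $\theta=\theta(\eps,j)\le\frac14$, this gives the coin needed in step (3).

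\emph{Symmetry.} The non-edges of a tour cover each of its positions exactly once, and $p_{xy}=\lambda_x\lambda_y(1-p_{xy})$. Hence
\[\prod_i|A_{z_iz_{i+1}}-p_{z_iz_{i+1}}|=\prod_i\lambda_{z_i}(1-p_{z_iz_{i+1}}),\]
which is the same for $H$ and $H^z$. So are the numbers $\bar\kappa_x$, and therefore so is $\bar w(z)$. The probability of moving from $H$ to $H'\ne H$ is $\theta\,\E_k\sum_{z:H^z=H'}\bar w(z)$, which is thus symmetric. Every move changes $uv$, so
\[t(H)=\theta\alpha(1+f(H)),\qquad\text{where}\qquad1+f(H)=\frac1\alpha\,\E_k\sum_{z\text{ proper}}\bar w(z).\]

\emph{The probe.} We compare this sum with (\ref{eq:total}) in two steps. First we remove the bars. The difference $\bar\kappa_x-\kappa_x$ is the sum of $p_{xy}$ over the edges of $z$ at $x$. It is explicit given $z$, and is $O_j(h_x\Delta/M)$. Thus $(\bar\kappa-\kappa)/N=\cO_j(\Delta/M)$, and
\[\frac{h_x}{\kappa_x}-\frac{h_x}{\bar\kappa_x}=\frac{\bar\kappa_x-\kappa_x}{h_x}\cdot\frac{h_x}{\kappa_x}\cdot\frac{h_x}{\bar\kappa_x}=\cO_j(\Delta/M).\]
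Telescoping in (\ref{eq:ratio}) and averaging over the proposal, we see that replacing $\bar w$ by $w$ changes $f$ by $\cO_j(\Delta/M)$.

Next we include the improper tours. Call the uniform oriented edges of step (2) \emph{free}. A \emph{collision} is the event that a specified end of a specified free edge equals $y$, where $y$ is either the entry of $z$ in a specified position outside that edge, or a specified end of a pinned pair. There are $\Gamma=O_j(K)$ possible collisions.

A tour with no collision is proper. Indeed, each end of a free edge then occurs once in $z$ and meets no pin. The only pairs containing no such end are $uv$ and, when $uv\notin H$, the two edges $uz_1$ and $z_{2k}v$. These are distinct and unpinned, and are not loops.

Given the rest of the proposal, a collision has probability $h_y/N\le\Delta/N$, and one neighbour query draws the free edge conditional on it. We can therefore use the estimator of Karp and Luby \cite{kl}. Choose one of the $\Gamma$ collisions uniformly, draw the rest of the proposal, and force that collision. Output $0$ if it is impossible, or if the result is not an improper tour. Otherwise, run the probe for (\ref{eq:ratio}), multiply by $\Gamma h_y/N$, and divide by the number of collisions that occur. That number is found in constant time by storing the number of pins at each vertex. This shows that
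\[\frac1\alpha\,\E_k\sum_{z\text{ improper}}w(z)=\cO_j(K\Delta/M).\]

The probe for $f$ first reads $uv$ to decide which case of (\ref{eq:total}) applies. By Lemma \ref{lem:mix} and the rule for sums, its amplitude and cost satisfy
\[a(1+b)=O(j2^{-j})+O_j(\eta+M^{-\eps/2}).\]
Choosing first $j$, then $\eta$, and then $M$ large makes this at most $\frac1{20}$.
\end{proof}

\subsection{Pin and Release}

\algbox{C}{Pin and Release for graphs with given degree sequence.
\begin{enumerate}\itemsep0pt
\item[(1)] Start at the refinement in which all $M$ vertices have degree $1$. Let $G$ be a uniform perfect matching on them.
\item[(2)] Let $x$ be the next auxiliary leaf, let $u$ be the vertex it belongs to, and let $y$ be the neighbour of $x$. If $y\ne u$ and $uy\notin G$, merge $x$ into $u$. Otherwise, pin the edge $xy$, and also the edge $uy$ if $y\ne u$.
\item[(3)] While there are pins, take the newest pin $e$, and form $H$ using the other pins. If an end of $e$ is not a vertex of $H$, discard $e$. Otherwise, run Algorithm A with the chain of Algorithm B, and replace $e$ by the pins it returns. If there are ever more than $K$ pins, restart from (1).
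\item[(4)] If an auxiliary leaf remains, go to (2). Otherwise, output $G$.
\end{enumerate}
The function $g$ is recomputed at equal intervals, as specified for (W3).}

\begin{theorem}\label{thm:main}
Fix $0<\eps\le\frac12$. Given any $\eps$-flexible graphical sequence with $m$ edges, an exactly uniform simple graph with that degree sequence can be sampled in expected time $O_\eps(m)$.
\end{theorem}

\begin{proof}
If $M$ is bounded in terms of $\eps$, we use the classical sampler. Otherwise we use Algorithm C. Let the \emph{history} of a run consist of its successive refinements and pins, together with the final option and record of each call to Algorithm A.

\emph{Uniformity.} We claim that, given the history, $G$ is uniform on the simple graphs with the current degrees that agree with the current pins. This holds at the start.

In step (2), suppose $u$ has degree $t$ and the merge succeeds. Each graph of the next refinement arises from exactly $t+1$ graphs on which the merge succeeds, one for each edge at $u$ that could have belonged to $x$. So the claim persists. If the merge fails, the event that it fails with a given $y$ is exactly the event that the new pins hold.

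In step (3), a discarded pin is implied by the other pins, and in all other cases Propositions \ref{prop:release} and \ref{prop:switch} apply. This proves the claim. Since the history determines whether we restart, the output is exactly uniform.

\emph{Merges.} At step (2) there are no pins. Let $y\in U\setminus\{x,u\}$. By the last claim of Proposition \ref{prop:release} and (W2), we have $\P(xy\in G)\ge ch_y/M$. Now apply the same claim with the edge $xy$ pinned. It gives $\P(uy\notin G\mid xy\in G)\ge c$; when $y$ is a leaf, this probability is $1$. Summing over $y$ shows that a merge succeeds with probability at least $c$, given the history. So one run performs step (2) $O(M)$ times in expectation.

\emph{Releases.} Step (3) starts with at most two pins. At each iteration, given the history, the change $J$ in the number of pins is at least $-1$, has mean at most $-\theta/2$, and has bounded moments. By optional stopping, the expected number of iterations is at most $4/\theta$.

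To bound the chance of a restart, let $J'=\min(J,\sqrt K)$. By Markov's inequality with a moment of order greater than $4/\eps$, the probability that some iteration has $J\ne J'$ is $o(1/M)$. Also, for large $M$,
\[\E\,e^{J'/\sqrt K}\le1+\frac{\E J'}{\sqrt K}+\frac{\E J'^2}K\le1.\]
By the maximal inequality for supermartingales, the partial sums of $J'$ ever exceed $K-2$ with probability at most $e^{-(K-2)/\sqrt K}=o(1/M)$. Summing over all executions of step (3), a run restarts with probability $o(1)$.

\emph{Time.} Store the unpinned edges in one global array and one array per vertex, with a hash table giving their positions. Every query, insertion and deletion then takes constant expected time, and hence so does every iteration of step (3). All coins have rational biases of $O(\log m)$ bits, apart from $O(l^2)$ further bits in stage $l$ of the factory in Lemma \ref{lem:factory}, which do not affect the bounds there. Step (1) and the computations of $g$ take time $O(M)$. Thus a run takes expected time $O(M)$, and the expected number of runs is $1+o(1)$.
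\end{proof}

\subsection{Regular, power-law and dense graphs}\label{sec:families}

\begin{corollary}\label{cor}
Fix $0<\eps\le\frac12$, $\gamma>2$ and $B>0$. An exactly uniform graph can be sampled in expected time $O(m)$ for every graphical sequence in each of the following classes.
\begin{enumerate}\itemsep0pt
\item[(a)] Sequences with $\Delta^2\le(1-\eps)M$.
\item[(b)] Regular sequences of any degree $1\le d\le n-1$, with an absolute implied constant.
\item[(c)] Sequences with $\sum_{i\le\Delta}d_i\le(\frac12-\eps)M$ and $\Delta\le M^{1-\eps}$.
\item[(d)] Sequences in which, for each $t\ge1$, at most $Bnt^{1-\gamma}$ degrees are $t$ or more.
\item[(e)] Sequences with $\eps n\le d_i\le(1-\eps)n$ whose Erd\H os--Gallai inequalities of index $k\ge\eps n$ hold with $\eps n^2$ to spare.
\end{enumerate}
\end{corollary}

\begin{proof}
We may assume that $m$ is large. Write $s_k=\sum_{i\le k}d_i\le k\Delta$, and let $r_k$ be the right side of (F1).

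For (a), conditions (F2) and (F3) are immediate. If $k\le\Delta$, then $\min(d_i,k)\ge kd_i/\Delta$, so $r_k\ge kM/\Delta\ge(1+\eps)k\Delta$. If $k>\Delta$, then $r_k=k^2+M-s_k\ge2k\sqrt M-k\Delta\ge(1+\eps)k\Delta$.

For (b), if $d\le n/2$, then (a) applies with $\eps=\frac12$. Otherwise we sample the complement and invert it, in time $O(n^2)=O(m)$.

For (c), only (F1) needs checking. For $i>\Delta$ we have $d_i\le s_\Delta/\Delta$. So if $k\le\Delta$, then
\[r_k\ge(M-s_\Delta)\min(1,k\Delta/s_\Delta)\ge(1+\eps)\min(s_\Delta,k\Delta)\ge(1+\eps)s_k.\]
If $k>\Delta$, then $s_k\le s_\Delta+(k-\Delta)\Delta\le s_\Delta+k^2/4$. Hence $(2+\eps)s_k\le M+k^2$, which is (F1).

For (d), we have $d_k\le(Bn/k)^{1/(\gamma-1)}$. This gives $M=\Theta(n)$, $\Delta=O(n^{1/(\gamma-1)})$ and $s_\Delta=o(n)$, so (c) applies with a suitable $\eps$.

For (e), if $k\le\eps n$, then $r_k=kn\ge(1+\eps)s_k$. For larger $k$, we have $r_k-s_k\ge\eps n^2\ge\eps s_k$. Finally, $M-s_\Delta\ge\eps^2n^2$ and $\Delta\le\sqrt{M/\eps}$, so the sequence is $\eps^2$-flexible.
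\end{proof}

The first condition in (c) is close to the stability condition of Gao and Greenhill \cite{gg}. Class (d) is the power-law class of \cite{gw2,agw}, and (e) is the kind of dense sequence studied in \cite{bh,cds}.

\begin{remark}\label{rem:sharp}
The threshold in (a) is natural in two ways. At $\Delta^2=M$ there are already non-graphical sequences of even sum, such as $\Delta$ vertices of even degree $\Delta$. Beyond the threshold, the problem contains that of sampling with arbitrary degrees. Given any graphical sequence on $n$ vertices, add $n'=\lceil n/\eps\rceil$ vertices adjacent to every other vertex. The realisations of the two sequences correspond bijectively, and the new one has $\Delta=n+n'-1$ and $M\ge n'\Delta$, so $\Delta^2\le(1+\eps)M$. A linear-time sampler for that range would thus sample every degree sequence in time $O(n^2)$.
\end{remark}

\section{Conclusion}

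The $m^{1/4}$ barrier shared by earlier fast samplers comes from requiring the total bias to be small. Once bias can be repaired locally, exact sampling in linear time extends to $\Delta^2\le(2-\eps)m$, and to all flexible sequences.

The main remaining question is whether it extends to every graphical sequence. Each of our hypotheses has a definite role. Conditions (F1) and (F2) keep the weights within constant factors of $h_xh_y/M$ on a large set of pairs, which makes the alternating walk mix in a bounded number of steps. Condition (F3) makes collisions rare. Sequences close to that of a threshold graph, and the multi-star sequences treated separately in \cite{zhao}, fall outside these conditions.

A second question is practical. Our constants come from long switchings, nested Bernoulli factories and an exhaustive search for the weights, and they are far too large for use. Algorithm A accepts any symmetric chain with a good enough probe, so shorter switchings may give a usable sampler for sparser sequences.

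\end{document}
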